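\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,natbib,dsfont}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{property}{Property}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Extremograms of regularly varying time series and invariant metrics of negative type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spectral tail processes of stationary regularly varying time series are characterized by the time change formula. For their most common summary, the extremogram $\chi$, no counterpart of Herglotz's theorem is known. Two conditions are necessary: $\chi$ is positive definite, and $1-\chi$ satisfies the triangle inequality. We determine how far they are from being sufficient. If a non-negative sequence with these properties is at most $1-\delta$ at all non-zero lags, then a stationary max-stable process reproduces $1-\chi$ up to a factor $O(\log(1/\delta))$. Our main result is that a factor $(\log(1/\delta))^{1-o(1)}$ cannot be avoided. The proof yields translation invariant metrics of negative type, on $\Z$ and on finite cyclic groups, with arbitrarily large $L^1$-distortion. Thus the Goemans--Linial conjecture fails on abelian groups. This answers a question of Austin, Naor and Valette and shows that their upper bound is optimal up to factors of lower order.
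\end{abstract}

\section{Introduction}\label{Sec:Intro}
Regular variation is the usual framework for describing the dependence between extreme observations of a stationary time series. It encodes this dependence in one limiting object, the spectral tail process. In applications one often estimates only a sequence of numbers derived from it, the extremogram, which takes the place of the autocorrelation function. Herglotz's theorem says which sequences are autocorrelation functions. This article is about the corresponding question for extremograms.

Throughout, $\|\cdot\|$ is a fixed norm on the state space $\R^d$. We write $|v|$ for the Euclidean norm of a vector, $|v|_1$ for the sum of the absolute values of its real coordinates, and $\|T\|_p$ for the $L^p$-norm of a random variable.

\begin{definition}
A stationary time series $(X_t)_{t\in\Z}$ in $\R^d$ is \emph{regularly varying} with index $\alpha>0$ and \emph{spectral tail process} $(\Theta_t)_{t\in\Z}$ if, as $x\to\infty$, the finite-dimensional distributions of $(X_t/x)_{t\in\Z}$ given $\|X_0\|>x$ converge to those of $(R\Theta_t)_{t\in\Z}$. Here $\|\Theta_0\|=1$, and $R$ is Pareto$(\alpha)$ distributed and independent of $(\Theta_t)_{t\in\Z}$. The \emph{extremogram} of the series is
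\[
\chi(h)=\lim_{x\to\infty}P(\|X_h\|>x\mid\|X_0\|>x)=E\min(\|\Theta_h\|^\alpha,1),\qquad h\in\Z .
\]
\end{definition}

\begin{remark}\label{rem:TCF}
By \cite{BaSe09}, a spectral tail process satisfies the time change formula
\begin{equation}\label{TCF}
E f((\Theta_{t-i})_{t\in\Z})=E\big(f((\Theta_t/\|\Theta_i\|)_{t\in\Z})\,\|\Theta_i\|^\alpha\big),\qquad i\in\Z,
\end{equation}
for all bounded measurable $f$ which vanish on sequences with $\theta_0=0$. The integrand on the right is read as $0$ if $\Theta_i=0$. \cite{Ja19}, Theorem 4.2, proved the converse: every process in $[0,\infty)^d$ with $\|\Theta_0\|=1$ and \eqref{TCF} is the spectral tail process of a stationary max-stable process.
\end{remark}

So the realization problem is solved for the whole spectral tail process. For the extremogram of \cite{DaMi09}, also called the tail correlation function, the standard necessary conditions are the following; see \cite{ScTa03}, \cite{StBaSc15} and Lemma \ref{lem:L1} below.

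\begin{property}[PT]
A function $\chi:G\to[0,1]$ on an abelian group $G$ satisfies \emph{Property (PT)} if $\chi(0)=1$, $\chi$ is positive definite, and the triangle inequality
\[
1-\chi(s+t)\le(1-\chi(s))+(1-\chi(t)),\qquad s,t\in G,
\]
holds.
\end{property}

\begin{remark}
Under Property (PT), $d_\chi(s,t)=1-\chi(s-t)$ is a translation invariant pseudometric. It is of \emph{negative type}, which means that $\sqrt{d_\chi}$ embeds isometrically into a Hilbert space. The \emph{$L^1$-distortion} $c_1(d_\chi)$ is the infimum of all $D$ for which there is a map $f:G\to L^1$ with
\[
d_\chi(s,t)\le\|f(s)-f(t)\|_1\le D\,d_\chi(s,t),\qquad s,t\in G .
\]
\end{remark}

Exact descriptions of tail correlations are complicated. On a finite index set they form a polytope with a rapidly growing list of facets (\cite{FiStSc17}), and deciding membership is NP-complete (\cite{JaNeSt23}). We therefore ask whether Property (PT) is sufficient up to a constant factor in $1-\chi(h)$, the probability that an exceedance is not repeated at lag $h$. Call $\chi'$ a \emph{$D$-approximation} of $\chi$ if, for some $\lambda>0$,
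\[
\lambda(1-\chi(h))\le1-\chi'(h)\le D\lambda(1-\chi(h)),\qquad h\in\Z .
\]
Let $\mathcal D(\delta)$ be the infimum of all $D$ such that every $\chi:\Z\to[0,1]$ with Property (PT) and $\sup_{h\ne0}\chi(h)\le1-\delta$ has a $D$-approximation which is an extremogram. We show that $\mathcal D$ is unbounded and find its growth: for absolute constants $c,C>0$ and all small $\delta$,
\begin{equation}\label{Eq:main}
c\,\frac{\log(1/\delta)}{(\log\log(1/\delta))^2}\le\mathcal D(\delta)\le C\log(1/\delta).
\end{equation}
The upper bound is Theorem \ref{the:upper}. The lower bound, which is the main result, follows from a lower bound for $c_1(d_\chi)$; see Theorem \ref{the:main} and Corollary \ref{cor:series}.

The link between tail dependence and embeddings into $L^1$ was developed in \cite{JaNeSt23}. Through it our question meets a known problem of metric geometry. Goemans and Linial conjectured that metrics of negative type have uniformly bounded $L^1$-distortion. This was disproved by \cite{KhVi15}. A counterexample which is an invariant metric on a group, the Heisenberg group, is due to \cite{LeNa06} and \cite{ChKl10}; see \cite{NaYo18} for sharp bounds on Heisenberg groups. \cite{AuNaVa10} asked whether the conjecture holds for invariant metrics on finite \emph{abelian} groups. They proved the bound $O(\log\ell)$ for groups in which $\ell g=0$ for all $g$, and Theorem \ref{the:upper} is a version of that bound for time series. We know of no earlier unbounded lower bound in the abelian case. Corollary \ref{cor:groups} gives a negative answer already for cyclic groups, and shows that $O(\log\ell)$ is optimal up to a factor $(\log\log\ell)^2$.

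Some ideas in the proof have antecedents. Adding up a loss of length over many scales is the principle of coarse differentiation, as used for $L^1$ in \cite{LeRa10} and \cite{LeSi11}. Smoothing an embedding before differentiating it goes back to \cite{Bo87}. The fact that convex ordering of all one-dimensional projections does not give a martingale coupling appears in \cite{ElHi92}. The new ingredients are a rule which combines nested seminorms into one metric of negative type without any loss (Proposition \ref{prop:glue}), and a pair of seminorms for which $L^1$ admits no such rule (Lemmas \ref{lem:pair} and \ref{lem:mart}).

Section \ref{Sec:upper} proves the upper bound in \eqref{Eq:main}. Section \ref{Sec:construction} constructs a metric of negative type on a vector space, and Section \ref{Sec:lower} shows that it is far from $L^1$. In Section \ref{Sec:final} we transfer it to $\Z$ and to finite groups.

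\section{Construction of a max-stable process with approximately given extremogram}\label{Sec:upper}
We first recall why extremograms are related to $L^1$.

\begin{lemma}\label{lem:L1}
An extremogram $\chi$ satisfies Property (PT). For each finite $I\subset\Z$ there are an integer $J$ and a map $f:I\to\R^J$ with $|f(s)-f(t)|_1=d_\chi(s,t)$ for $s,t\in I$.
\end{lemma}
\begin{proof}
For non-empty $A\subset I$, the ratios $P(\{t\in I:\|X_t\|>x\}=A)/P(\|X_0\|>x)$ lie in $[0,1]$. Let $w_A$ be their limits along a common sequence $x\to\infty$. Then $\chi(s-t)=\sum_Aw_A\mathds{1}_A(s)\mathds{1}_A(t)$, so $\chi$ is positive definite. The map $f(t)=(w_A\mathds{1}_A(t)/2)_A$ has the stated property, which implies the triangle inequality.
\end{proof}

\begin{theorem}\label{the:upper}
Let $\chi:\Z\to[0,1]$ satisfy Property (PT), and put $\delta_h=1-\chi(h)$. There is a stationary max-stable process whose extremogram $\chi'$ satisfies
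\[
\delta_h/\pi\le1-\chi'(h)\le\delta_h\big(1+4\log(1/\delta_h)\big),\qquad h\in\Z,
\]
where the right side is $0$ if $\delta_h=0$. In particular, $\mathcal D(\delta)\le\pi(1+4\log(1/\delta))$.
\end{theorem}
\begin{proof}
By Herglotz's theorem, $\chi(h)=E\cos(2\pi hW)$ for a random variable $W$. Let $U$ be uniform on $[0,1)$ and independent of $W$. Let $B_t$ be the indicator of the event that the fractional part of $U+tW$ is less than $1/2$. Then $(B_t)$ is stationary. Let $(\Theta_t)$ have the law of $(B_t)$ given $B_0=1$. Both sides of \eqref{TCF} equal $2E(f((B_t)_{t})B_i)$. By Remark \ref{rem:TCF}, $(\Theta_t)$ is the spectral tail process of a stationary max-stable process. Its extremogram satisfies
\[
1-\chi'(h)=P(B_h=0\mid B_0=1)=2E\operatorname{dist}(hW,\Z).
\]
The lower bound follows from $1-\cos(2\pi x)\le2\pi\operatorname{dist}(x,\Z)$.

Let $0<u\le1/2$ and $k=\lceil1/u\rceil$. If $\operatorname{dist}(x,\Z)\ge u$, then $|\sum_{l=1}^k\cos(2\pi lx)|\le1/(2u)\le k/2$. The triangle inequality gives $\delta_{lh}\le l\delta_h$. Hence
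\[
P(\operatorname{dist}(hW,\Z)\ge u)\le\frac2k\sum_{l=1}^k\delta_{lh}\le(k+1)\delta_h\le\frac{2\delta_h}{u}.
\]
Integrating over $u$, with the trivial bound for $u\le\delta_h/2$, gives the upper bound.
\end{proof}

\section{Construction of metrics of negative type from nested seminorms}\label{Sec:construction}
The metric that we construct resembles a different seminorm at each scale. The seminorm decreases as the scale grows, but it stays the same in certain directions. In Section \ref{Sec:lower} we show that an embedding into $L^1$ loses a fixed amount of length in these directions at every change of seminorm.

Let $V$ be a Euclidean space. A function $\psi:V\to[0,\infty)$ with $\psi(0)=0$ is \emph{negative definite} if $\exp(-s\psi)$ is positive definite for all $s>0$. For $1<p<2$ we call $N$ an \emph{$L^p$-seminorm} if
\[
N(v)^p=\int|\ip{\zeta}{v}|^p\,\mu(d\zeta)<\infty,\qquad v\in V,
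\]
for a finite measure $\mu$ on $V$. Gaussian measures show that Euclidean seminorms are of this form. We use the following standard facts; see \cite{BeChRe84}, Chapter 3, and \cite{ScSoVo12}, Theorem 7.3.
\begin{itemize}
\item If $N$ is an $L^p$-seminorm, then $N^p$ is negative definite.
\item Negative definiteness is preserved under sums and under composition with a Bernstein function which vanishes at $0$. Bernstein functions are non-decreasing and concave.
\item The reciprocal of a non-zero Stieltjes function is a Bernstein function. This applies to positive linear combinations of the functions $u^{-\gamma}$, $0<\gamma\le1$.
\end{itemize}
Write $\eps=p-1$ and
\[
g_r(t)=\frac{t}{1+(t/r)^\eps},\qquad t\ge0,\ r>0.
\]

\begin{proposition}\label{prop:glue}
Let $N_0\le N_1\le\dots\le N_K$ be $L^p$-seminorms on $V$, and let $r_1>\dots>r_K>0$. Then
\begin{equation}\label{Eq:psi}
\psi(v)=N_0(v)+\sum_{j=1}^K\Big(g_{r_j}(N_j(v))-g_{r_j}(N_{j-1}(v))\Big)
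\end{equation}
is negative definite and subadditive, and $\psi\le N_K$.
\end{proposition}
\begin{proof}
Put $\lambda_0=0$, $\lambda_j=r_j^{-\eps}$ and $f_j(t)=t/(1+\lambda_jt^\eps)$. Thus $f_0(t)=t$ and $f_j=g_{r_j}$ for $j\ge1$. Let $h_j=f_j-f_{j+1}$ for $j<K$, and $h_K=f_K$. Then
\[
\psi(v)=\sum_{j=0}^Kh_j(N_j(v)),\qquad\sum_{j=0}^Kh_j(t)=t .
\]
We have $1/f_j(t)=t^{-1}+\lambda_jt^{-(1-\eps)}$ and, for $j<K$,
\[
\frac{\lambda_{j+1}-\lambda_j}{h_j(t)}=t^{-(1+\eps)}+(\lambda_j+\lambda_{j+1})t^{-1}+\lambda_j\lambda_{j+1}t^{-(1-\eps)} .
\]
Since $p=1+\eps$, each function $u\mapsto h_j(u^{1/p})$ is a Bernstein function which vanishes at $0$. Hence $\psi$ is negative definite. Also, each $h_j$ is non-decreasing, so $\psi\le N_K$.

Let $a_j=N_j(v)$ and $b_j=N_j(w)$. By the monotonicity of the $h_j$,
\[
\psi(v+w)\le\sum_{j=0}^Kh_j(a_j+b_j)=a_0+b_0+\sum_{j=1}^K\big(f_j(a_j+b_j)-f_j(a_{j-1}+b_{j-1})\big).
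\]
Each $f_j$ is a Bernstein function and hence concave. As $a_j\ge a_{j-1}$ and $b_j\ge b_{j-1}$, this gives
\begin{align*}
f_j(a_j+b_j)-f_j(a_{j-1}+b_j)&\le f_j(a_j)-f_j(a_{j-1}),\\
f_j(a_{j-1}+b_j)-f_j(a_{j-1}+b_{j-1})&\le f_j(b_j)-f_j(b_{j-1}).
\end{align*}
Adding these inequalities yields $\psi(v+w)\le\psi(v)+\psi(w)$.
\end{proof}

From now on $K$ is a sufficiently large integer, and
\begin{equation}\label{Eq:par}
n=K^3,\qquad M=n^3,\qquad\eps=1/\log M,\qquad p=1+\eps,\qquad Q=M^{2/\eps}.
\end{equation}
Then $M^\eps<3$ and $Q^\eps=M^2$, and $Q$ grows faster than every power of $M$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $K\to\infty$, with absolute constants.

Let $H=H_1\oplus H_2$, where $H_1=(\C^n)^3$ and $H_2=\C^{n\times n\times n}$. We regard these as real Euclidean spaces, with the real part of the Hermitian product as inner product. Thus $\dim H=6n+2M\le3M$. Elements of $H$ are written $y=(x,z)$, and $|z|_p=(\sum_{i,j,k}|z_{ijk}|^p)^{1/p}$. Note that $|z|\le|z|_p\le\sqrt M|z|$. Let $\omega$ be a primitive third root of unity.

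\begin{lemma}\label{lem:pair}
There is an absolute constant $\kappa\in(0,1)$ such that, for large $K$, there are $L^p$-seminorms $N_-\le N_+$ and a probability measure $\sigma$ on $H$ with the following properties.
\begin{enumerate}
\item $N_-(0,z)=0$ and $\kappa|z|_p\le N_+(x,z)\le|x|+3|z|_p$ for all $(x,z)\in H$.
\item There are numbers $a_*\le\kappa^{-2}$ and $b_*\in[\kappa,\kappa^{-1}]$ such that every $e=(x,z)$ in the support of $\sigma$ satisfies $N_-(e)=N_+(e)=1$, $|x|=a_*$ and $|z|=b_*$.
\item The measure $\sigma$ is invariant under $(x,z)\mapsto(\omega x,z)$, and
\[
\int\ip{\beta}{z}^2\,\sigma(d(x,z))=\frac{b_*^2|\beta|^2}{2M},\qquad\beta\in H_2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $a=(a^1,a^2,a^3)$ be a standard Gaussian vector in the real space $H_1$, and define $b\in H_2$ by $b_{ijk}=a^1_ia^2_ja^3_k$. Then $\ip ax$ is centered normal with variance $|x|^2$, and $E\ip bz^2=4|z|^2$. With $\kappa$ to be chosen below, define an $L^p$-seminorm by
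\[
N_+(x,z)^p=E|\ip ax+\ip bz|^p+\kappa^p|z|_p^p .
\]
It satisfies the bounds in (i).

We show that a suitable $z\ne0$ makes $N_+(x,z)$ smaller than $N_+(x,0)$. Let $\gamma_i=\operatorname{Re}a^i_1$ and
\[
T=(\gamma_1+\gamma_2+\gamma_3)/\sqrt3=\ip a{x_0},\qquad T'=\operatorname{Re}b_{111}=\ip b{z_0},
\]
where $|x_0|=|z_0|_p=1$. The law of $(T,T')$ does not depend on $n$. Given $T$, the $\gamma_i$ are Gaussian with mean $T/\sqrt3$ and pairwise covariance $-1/3$. Therefore
\[
E(T'\mid T)=E(\gamma_1\gamma_2\gamma_3\mid T)=3^{-3/2}(T^3-3T).
\]
The derivative of $t\mapsto E|T+tT'|$ at $0$ is thus $3^{-3/2}(E|T|^3-3E|T|)=-3^{-3/2}E|T|<0$. Fix $t,\kappa\in(0,1)$ with $\|T+tT'\|_1<\|T\|_1-3\kappa$. Since $p\to1$, the same inequality holds for the $L^p$-norms when $K$ is large. Then $N_+(x_0,tz_0)\le\|T\|_p-2\kappa$.

Let $\nu$ be the minimum of $N_+$ on $\{(x,z):|x|=1\}$. By (i) it is attained, say at $(x_*,z_*)$. The triangle inequality in $L^p$ gives
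\[
\|T\|_p-2|z_*|\le\nu\le\|T\|_p-2\kappa .
\]
Hence $|z_*|\ge\kappa$ and $\kappa^2\le\kappa|z_*|\le\nu\le1$. Put $N_-(x,z)=\nu|x|$. By homogeneity, $N_-\le N_+$.

Consider the compact group which acts on each of the three copies of $\C^n$ by permuting the coordinates and multiplying them by complex numbers of modulus one. It acts on $H_2$ by the tensor product of these three maps. It preserves the law of $(a,b)$ and the quantities $|x|$, $|z|$ and $|z|_p$, hence also $N_-$ and $N_+$. Let $\sigma$ be the law of the image of $(x_*,z_*)/\nu$ under a Haar distributed group element. Then (ii) holds with $a_*=1/\nu$ and $b_*=|z_*|/\nu$.

Multiplication of $H_1$ by $\omega$ belongs to the group and acts trivially on $H_2$, because $\omega^3=1$. This gives the invariance in (iii). Finally, averaging $\ip\beta z^2$ over the phases gives $\frac12\sum|\beta_{ijk}|^2|z_{ijk}|^2$, and averaging this over the permutations gives $|\beta|^2|z|^2/(2M)$.
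\end{proof}

We now turn this pair into a chain. Let $V=H^{\otimes K}$ be the real tensor power, identified with $\R^m$ through the product basis, so that $m\le(3M)^K$. Let $\mu_\pm$ be measures which represent $N_\pm$. For $0\le j\le K$ put
\[
N_j(v)^p=\int|\ip{\zeta_1\otimes\dots\otimes\zeta_K}{v}|^p\prod_{i\le j}\mu_+(d\zeta_i)\prod_{i>j}\mu_-(d\zeta_i).
\]
If all variables except $\zeta_j$ are fixed, the integrand equals $|\ip{\zeta_j}{y}|^p$ for some $y\in H$. So Fubini's theorem and $N_-\le N_+$ give $N_{j-1}\le N_j$. Moreover,
\begin{equation}\label{Eq:product}
N_j(y_1\otimes\dots\otimes y_K)=\prod_{i\le j}N_+(y_i)\prod_{i>j}N_-(y_i).
\end{equation}
In the rest of the paper, $\psi$ is the function \eqref{Eq:psi} for these seminorms and $r_j=Q^{2-5j}$. Applying \eqref{Eq:product} to the basis vectors shows that
\begin{equation}\label{Eq:lip}
\psi(v)\le N_K(v)\le3^K|v|_1,\qquad v\in V.
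\end{equation}

\section{A lower bound for embeddings into $L^1$}\label{Sec:lower}
For $\xi=(\xi_1,\xi_2)\in H$ let $\Phi(\xi)=\int|\ip\xi e|\,\sigma(de)$. This function is convex, so its mean decreases under conditioning. The next lemma says that the decrease is substantial if conditioning removes a large second component.

\begin{lemma}\label{lem:mart}
Let $\xi=(\xi_1,\xi_2)$ be an integrable random vector in $H$, and let $\xi'=E(\xi\mid\mathcal G)$ for a $\sigma$-algebra $\mathcal G$. Then
\[
E\Phi(\xi)-E\Phi(\xi')\ge\frac{\kappa}{6M}E|\xi_2|-\frac{1}{\kappa^2\sqrt M}E|\xi_1|-\frac2\kappa E|\xi_2'| .
\]
\end{lemma}
\begin{proof}
For $e=(x,z)$ in the support of $\sigma$ put
\[
s(e)=\operatorname{sign}\ip{\xi_1'}{x},\qquad\Delta(e)=|\ip\xi e|-s(e)\ip\xi e\ge0,
\]
with $\operatorname{sign}0=0$. The variable $s(e)$ is $\mathcal G$-measurable, and $s(e)\ip{\xi'}e\ge|\ip{\xi'}e|-2b_*|\xi_2'|$. Hence
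\begin{equation}\label{Eq:m1}
E\int\Delta\,d\sigma\le E\Phi(\xi)-E\Phi(\xi')+2b_*E|\xi_2'| .
\end{equation}

Now fix a realization, and write $t(e)=\ip{\xi_2}z$ and $A=a_*|\xi_1|$. Let $e_k=(\omega^kx,z)$ for $k=0,1,2$. The three numbers $\ip{\xi_1'}{\omega^kx}$ add up to zero, so $s(e_k)t(e)\le0$ for some $k$. If $|t(e)|>A$, then $\ip\xi{e_k}$ has the sign of $t(e)$ and modulus at least $|t(e)|-A$. For this $k$ we therefore have $\Delta(e_k)\ge(|t(e)|-A)_+$. The invariance of $\sigma$ gives
\begin{equation}\label{Eq:m2}
\int\Delta\,d\sigma\ge\frac13\int(|t|-A)_+\,d\sigma .
\end{equation}

Let $\bar t=(\int t^2d\sigma)^{1/2}=b_*|\xi_2|/\sqrt{2M}$. Then $|t|\le\sqrt{2M}\,\bar t$ on the support of $\sigma$. Integrating $t^2\le|t|(|t|-A)_++A|t|$ yields $\bar t\le\sqrt{2M}\int(|t|-A)_+d\sigma+A$, that is,
\[
\int(|t|-A)_+\,d\sigma\ge\frac{b_*|\xi_2|}{2M}-\frac{a_*|\xi_1|}{\sqrt{2M}} .
\]
Together with \eqref{Eq:m1}, \eqref{Eq:m2} and Lemma \ref{lem:pair} (ii), this proves the claim.
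\end{proof}

We apply the lemma to the gradient of an embedding, smoothed at two different scales. The embedding enters only through the mean size of its increments.

\begin{definition}
A function $\rho$ on a finite-dimensional real vector space is an \emph{increment function} if
\[
\rho(y)=E|F(Y+Ly)-F(Y)|_1,
\]
where $Y$ is uniform on a torus $\R^k/\Lambda$, $L$ is a linear map into $\R^k$, and $F$ is a bounded Borel map from the torus to some $\R^J$.
\end{definition}

This class is closed under multiplication by positive constants and under composition with linear maps. The next lemma treats a single change of seminorm, which is described by
\[
\psi_*(y)=N_-(y)+g_{Q^2}(N_+(y))-g_{Q^2}(N_-(y)),\qquad y\in H .
\]

\begin{lemma}\label{lem:step}
Let $K$ be large, and let $\rho$ be an increment function on $H$ such that
\begin{equation}\label{Eq:hyp1}
\frac12\min(\psi_*(y),Q^2)-\frac{1+|y|}{Q}\le\rho(y)\le K\Big(\psi_*(y)+\frac{1+|y|}Q\Big),\qquad y\in H .
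\end{equation}
Then
\[
\int\big(\rho(e)-Q^{-5}\rho(Q^5e)\big)\,\sigma(de)\ge\frac{\kappa^2}{100}.
\]
\end{lemma}
\begin{proof}
We have $\psi_*(y)\le N_+(y)\le4\sqrt M|y|$, so $\rho(y)\le M(1+|y|)$. Let $\Gamma$ be a standard Gaussian vector in $H$, independent of $Y$. For $r\ge1$ it follows that $\|\rho(r\Gamma)\|_2\le M^2r$.

Put $F_r(w)=EF(w+rL\Gamma)$. For each $w$, the map $y\mapsto F_r(w+Ly)$ is a Gaussian convolution of a bounded function, so it is smooth with bounded derivatives. Denote its first two derivatives at $0$ in direction $y$ by $\partial_yF_r(w)$ and $\partial^2_yF_r(w)$. Differentiating the Gaussian density gives
\[
\partial_y^2F_r(w)=r^{-2}E\big((\ip\Gamma y^2-|y|^2)(F(w+rL\Gamma)-F(w))\big).
\]
By the Cauchy--Schwarz inequality,
\[
E|F_r(Y)-F(Y)|_1\le M^2r,\qquad E|\partial_y^2F_r(Y)|_1\le2M^2|y|^2/r .
\]
Let $S_r(y)=E|\partial_yF_r(Y)|_1$, and recall that all translates of $Y$ are uniform. For $t>0$, the quantity $E|F_r(Y+tLy)-F_r(Y)|_1$ lies between $\rho(ty)-2M^2r$ and $\rho(ty)$. By Taylor's formula, it also lies between $tS_r(y)-t^2M^2|y|^2/r$ and $tS_r(y)$. Hence
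\begin{equation}\label{Eq:compare}
\frac{\rho(ty)}t-\frac{2M^2r}{t}\le S_r(y)\le\frac{\rho(ty)}t+\frac{M^2|y|^2t}{r},\qquad r\ge1,\ t>0 .
\end{equation}

Let $F^1,\dots,F^J$ be the coordinates of $F$, and define random vectors $\xi^l$ in $H$ by
\[
\ip{\xi^l}y=\partial_yF^l_Q\big(Y+\sqrt{Q^8-Q^2}\,L\Gamma\big).
\]
Let $\hat\xi^l=E(\xi^l\mid Y)$. Since Gaussian variances add, $\ip{\hat\xi^l}y=\partial_yF^l_{Q^4}(Y)$. Thus
\[
\sum_lE|\ip{\xi^l}y|=S_Q(y),\qquad\sum_lE|\ip{\hat\xi^l}y|=S_{Q^4}(y).
\]
We sum the inequality of Lemma \ref{lem:mart} over $l$ and estimate its four terms.

1. Use the upper bound in \eqref{Eq:compare} with $(r,t)=(Q,1)$ and the lower bound with $(r,t)=(Q^4,Q^5)$. Since $|e|=O(1)$ on the support of $\sigma$,
\[
\sum_l\big(E\Phi(\xi^l)-E\Phi(\hat\xi^l)\big)\le\int\big(\rho(e)-Q^{-5}\rho(Q^5e)\big)\,\sigma(de)+O(M^2/Q).
\]

2. If $y$ is one of the $6n$ coordinate vectors of $H_1$, then $\psi_*(y)\le1$. So \eqref{Eq:hyp1} and \eqref{Eq:compare} with $t=1$ give $S_Q(y)\le2K$. Hence
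\[
M^{-1/2}\sum_lE|\xi_1^l|\le12nKM^{-1/2}=12K^{-1/2}.
\]

3. If $y$ is one of the $2M$ coordinate vectors of $H_2$, then $N_-(y)=0$ and $N_+(y)\le3$. Therefore $\psi_*(Q^3y)\le g_{Q^2}(3Q^3)\le3Q^3/M^2$. Now \eqref{Eq:hyp1} and \eqref{Eq:compare} with $(r,t)=(Q^4,Q^3)$ give $S_{Q^4}(y)=O(K/M^2)$. Hence
\[
\sum_lE|\hat\xi_2^l|=O(K/M).
\]

4. Let $y=(0,z)$, where all $M$ entries of $z$ are $\pm1$. Then $|z|_p=M^{1/p}\ge M/3$, so $\kappa M/3\le N_+(y)\le3M$. For $t=Q^2/(3M)$ we have $tN_+(y)\le Q^2$, and thus $tN_+(y)/2\le\psi_*(ty)\le Q^2$. The lower bounds in \eqref{Eq:hyp1} and \eqref{Eq:compare} give
\[
S_Q(y)\ge\frac{N_+(y)}4-O(M^3/Q)\ge\frac{\kappa M}{13}.
\]
The average of $|\ip\beta z|$ over all choices of signs is at most $|\beta|$. Hence $\sum_lE|\xi_2^l|\ge\kappa M/13$.

Altogether, the integral in the statement is at least $\kappa^2/78-o(1)$.
\end{proof}

The losses from the $K$ changes of seminorm in $\psi$ now add up.

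\begin{proposition}\label{prop:lower}
Let $K$ be large and $\eta=Q^{-6K}$. If $\rho$ is an increment function on $V$ with
\begin{equation}\label{Eq:hyp2}
\tfrac12\min(\psi(v),1)-\eta(1+|v|_1)\le\rho(v)\le D\big(\psi(v)+\eta(1+|v|_1)\big),\qquad v\in V,
\end{equation}
then $D\ge\kappa^2K/200$.
\end{proposition}
\begin{proof}
We may assume $D\le K$. For $0\le j\le K$ let $s_j=Q^{-5j}$ and
\[
A_j=\int\frac{\rho(s_j\,e_1\otimes\dots\otimes e_K)}{s_j}\,\sigma(de_1)\cdots\sigma(de_K).
\]
Fix $j\ge1$ and points $e_i$, $i\ne j$, in the support of $\sigma$. For $y\in H$ let
\[
\iota y=e_1\otimes\dots\otimes e_{j-1}\otimes y\otimes e_{j+1}\otimes\dots\otimes e_K .
\]
By \eqref{Eq:product}, $N_i(\iota y)$ equals $N_-(y)$ for $i<j$ and $N_+(y)$ for $i\ge j$. So only the $j$th term of the sum in \eqref{Eq:psi} remains. As $r_j=Q^2s_j$, we get $\psi(s_j\iota y)=s_j\psi_*(y)$. Furthermore, $|e_i|_1\le\sqrt{3M}|e_i|\le M$, so $|\iota y|_1\le M^K|y|$ and
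\[
\eta(1+|s_j\iota y|_1)/s_j\le(1+|y|)/Q .
\]
Since also $1/s_j\ge Q^2$, the increment function $y\mapsto\rho(s_j\iota y)/s_j$ satisfies \eqref{Eq:hyp1}. We apply Lemma \ref{lem:step} and integrate over the $e_i$ to obtain $A_j-A_{j-1}\ge\kappa^2/100$. Therefore $A_K\ge\kappa^2K/100$.

On the other hand, $\psi(s_Ke_1\otimes\dots\otimes e_K)=s_K$ for all $e_i$ in the support of $\sigma$. So \eqref{Eq:hyp2} gives $A_K\le D(1+Q^{-K}+\eta M^K)\le2D$.
\end{proof}

\section{Construction of sequences with Property (PT) which are far from all extremograms}\label{Sec:final}
It remains to move the example from $V$ to the groups of interest. We use three operations which preserve Property (PT).

\begin{lemma}\label{lem:ops}
\begin{enumerate}
\item If $\psi$ is negative definite and subadditive, then $\exp(-\psi)$ satisfies Property (PT).
\item Products of functions with Property (PT) satisfy Property (PT).
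\item Let $\varphi$ satisfy Property (PT) on $\Z^m$ and vanish outside a finite set $B$. Let $\Pi:\Z^m\to G$ be a homomorphism which is injective on $B$. Put $\chi(\Pi k)=\varphi(k)$ for $k\in B$, and $\chi=0$ outside $\Pi(B)$. Then $\chi$ satisfies Property (PT), and $\chi(\Pi k)\ge\varphi(k)$ for all $k\in\Z^m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds because $1-\exp(-s)$ is increasing and subadditive on $[0,\infty)$.

In (ii), positive definiteness is Schur's product theorem. For the triangle inequality it suffices to show that
\[
aa'+bb'-1\le(a+b-1)_+(a'+b'-1)_+,\qquad a,b,a',b'\in[0,1].
\]
If $a+b\le1$ or $a'+b'\le1$, the left side is at most $0$. Otherwise the right side exceeds the left by $(1-a)(1-b')+(1-b)(1-a')$.

In (iii), the inequality $\chi\circ\Pi\ge\varphi$ is clear. The Fourier transform of $\chi$ at a character $\gamma$ equals that of $\varphi$ at $\gamma\circ\Pi$, so it is non-negative. The inequality $\chi(s)+\chi(t)\le1+\chi(s+t)$ is trivial unless $s=\Pi k$ and $t=\Pi k'$ with $k,k'\in B$. In that case its left side is at most $1+\varphi(k+k')\le1+\chi(s+t)$.
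\end{proof}

\begin{theorem}\label{the:main}
There are absolute constants $c,C>0$ such that, for every sufficiently large $K$, there are positive integers $q$ and $m$ with
\[
\log q\le CK(\log K)^2,\qquad\log m\le CK\log K
\]
and the following property. Let $G$ be one of the groups
\[
\Z,\qquad\Z/\ell\Z\ \text{ with }\ell\ge(2q)^m,\qquad(\Z/\ell\Z)^m\ \text{ with }\ell\ge2q .
\]
Then there is a finitely supported function $\chi$ on $G$ which satisfies Property (PT),
\[
\chi(g)\le1-1/q\ \text{ for }g\ne0,\qquad\text{and}\qquad c_1(d_\chi)\ge cK .
\]
For $G=\Z$, the last bound holds already for the restriction of $d_\chi$ to $\{0,\dots,q(2q)^m-1\}$.
\end{theorem}
\begin{proof}
Let $m=\dim V$, $\tau=Q^{-7K}$ and $q=\lceil\tau^{-2}\rceil$. The bounds on $q$ and $m$ follow from \eqref{Eq:par}. The sequence $(1-|h|/q)_+$, $h\in\Z$, satisfies Property (PT): its Fourier transform is the Fej\'er kernel, and $\min(|h|/q,1)$ is subadditive. By Proposition \ref{prop:glue} and Lemma \ref{lem:ops}, the function
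\[
\varphi(k)=\exp(-\psi(\tau k))\prod_{i=1}^m(1-|k_i|/q)_+,\qquad k\in\Z^m,
\]
satisfies Property (PT) as well. It vanishes outside $B=\{k:\max_i|k_i|<q\}$, and $\varphi(k)\le1-1/q$ for $k\ne0$.

For the first two groups let $\Pi k=\sum_ik_i(2q)^{i-1}$, reduced modulo $\ell$ in the second case. For the third let $\Pi$ be reduction modulo $\ell$. In each case $\Pi$ is injective on $B$. Let $\chi$ be as in Lemma \ref{lem:ops} (iii). Only the bound on the distortion remains to be shown. For all $k\in\Z^m$,
\begin{equation}\label{Eq:dchi}
\tfrac12\min(\psi(\tau k),1)-|k|_1/q\le1-\chi(\Pi k)\le\psi(\tau k)+|k|_1/q .
\end{equation}
Here the upper bound follows from $\chi\circ\Pi\ge\varphi$. The lower bound follows from $1-\exp(-s)\ge\min(s,1)/2$ if $k\in B$, and it is negative otherwise.

If $G$ is finite, let $I=G$. If $G=\Z$, let $\ell=q(2q)^m$ and $I=\{0,\dots,\ell-1\}$. Suppose that $f:I\to L^1$ satisfies $d_\chi(s,t)\le\|f(s)-f(t)\|_1\le Dd_\chi(s,t)$. Finite subsets of $L^1$ embed isometrically into $(\R^J,|\cdot|_1)$ for some $J$ (\cite{DeLa97}, Chapter 4), so we may assume that $f$ takes values in $\R^J$. On the torus $\R^m/\tau\ell\Z^m$ define
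\[
F(w)=f(\Pi\lfloor w/\tau\rfloor).
\]
The integer part is taken coordinatewise, and for $G=\Z$ the argument of $f$ is reduced modulo $\ell$. Let $Y$ be uniform on the torus and $\rho(v)=E|F(Y+v)-F(Y)|_1$.

Fix $v\in V$ and let $k=\lfloor(Y+v)/\tau\rfloor-\lfloor Y/\tau\rfloor\in\Z^m$. This vector depends only on the fractional part of $Y/\tau$, and $|\tau k-v|_1\le m\tau$. We claim that
\begin{equation}\label{Eq:cond}
1-\chi(\Pi k)-\frac{|k|_1}q\le E\big(|F(Y+v)-F(Y)|_1\bigm|k\big)\le D\Big(1-\chi(\Pi k)+\frac{|k|_1}q\Big).
\end{equation}
For finite $G$ this holds because the two arguments of $f$ differ by $\Pi k$. For $G=\Z$, the argument belonging to $Y$ is uniform on $I$ and independent of $k$. So the two arguments differ by $\Pi k$ except with conditional probability at most $|\Pi k|/\ell\le|k|_1/q$. Since $d_\chi\le1$, \eqref{Eq:cond} follows.

By \eqref{Eq:lip} and the subadditivity of $\psi$, for large $K$,
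\[
|\psi(\tau k)-\psi(v)|\le(9M)^K\tau\le\frac\eta2,\qquad\frac{2|k|_1}q\le2\tau(|v|_1+m\tau)\le\frac\eta2(1+|v|_1).
\]
Together with \eqref{Eq:dchi} and \eqref{Eq:cond}, this shows that $\rho$ satisfies \eqref{Eq:hyp2}. Proposition \ref{prop:lower} gives $D\ge\kappa^2K/200$.
\end{proof}

The first corollary completes the proof of \eqref{Eq:main}.

\begin{corollary}\label{cor:series}
There is $c>0$ such that, for all small $\delta$, there is a finitely supported $\chi:\Z\to[0,1]$ with Property (PT) and $\sup_{h\ne0}\chi(h)\le1-\delta$ for which the following holds. If the extremogram of a stationary regularly varying time series is a $D$-approximation of $\chi$, then
\[
D\ge c\,\frac{\log(1/\delta)}{(\log\log(1/\delta))^2}.
\]
\end{corollary}
\begin{proof}
Apply Theorem \ref{the:main} with $G=\Z$ and the largest $K$ such that $CK(\log K)^2\le\log(1/\delta)$. By Lemma \ref{lem:L1}, an extremogram which is a $D$-approximation of $\chi$ gives an embedding of every finite subset of $(\Z,d_\chi)$ into $L^1$ with distortion at most $D$.
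\end{proof}

The second corollary answers the question of \cite{AuNaVa10}.

\begin{corollary}\label{cor:groups}
There is $c>0$ such that the following holds for all large $\ell$.
\begin{enumerate}
\item For some $m$, the group $(\Z/\ell\Z)^m$ carries an invariant metric of negative type with $L^1$-distortion at least $c\log\ell/(\log\log\ell)^2$.
\item The cyclic group $\Z/\ell\Z$ carries an invariant metric of negative type with $L^1$-distortion at least $c\log\log\ell/\log\log\log\ell$.
\end{enumerate}
\end{corollary}
\begin{proof}
In Theorem \ref{the:main}, $d_\chi$ is a metric because $\chi<1$ away from $0$. We have $\log(2q)=O(K(\log K)^2)$ and $\log\log((2q)^m)=O(K\log K)$. So $K$ may be taken to be a small multiple of $\log\ell/(\log\log\ell)^2$ in (i), and of $\log\log\ell/\log\log\log\ell$ in (ii).
\end{proof}

\begin{remark}
The proof of Lemma \ref{lem:L1} shows that an extremogram is even completely positive, that is, $\chi(s-t)$ is a Gram matrix of non-negative functions; cf.\ \cite{EmHoWa16}. Adding this requirement to Property (PT) does not change \eqref{Eq:main}. Indeed, let $(W_k)_{k\in\Z^m}$ be a centered Gaussian field with $\operatorname{Var}(W_k-W_{k'})=2\psi(\tau(k-k'))$. For $G=\Z$ put
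\[
u_{\Pi k}=q^{-m/2}\exp(W_k-\operatorname{Var}W_k),\qquad k\in\{0,\dots,q-1\}^m,
\]
and $u_t=0$ for all other $t\in\Z$. Then the sequence in Theorem \ref{the:main} equals $\chi(h)=\sum_tE(u_tu_{t+h})$, so it is completely positive.
\end{remark}

We do not know whether the factor $(\log\log(1/\delta))^2$ in \eqref{Eq:main} can be removed. In our construction it is the logarithmic range of scales needed for one change of seminorm.

\end{document}
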